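\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\title{On the genus of subvarieties of a generic abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a subvariety of dimension $d$ and codimension $c$ of a very generic abelian variety has geometric genus at least $m!$, where $m=\min\{d,\lfloor (c-1)/2\rfloor\}$. The bound holds even for the Euler characteristic of the canonical sheaf of a resolution. It follows that the least genus of a subvariety of intermediate dimension in a very generic abelian $g$-fold is $g^{\Theta(g)}$, as for complete intersections.
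\end{abstract}

\maketitle

\section{Introduction}

How small can the genus of a subvariety of a generic abelian variety be? Most of the work on this question concerns curves. On a very generic Jacobian of dimension $g\geq 4$ there is a single curve of genus $g$ up to birational equivalence \cite{BP}, and Marcucci \cite{M} showed that no genus strictly between $g$ and $2g-2$ occurs. On a very generic abelian variety of dimension $g\geq4$ every curve has genus greater than $g(g-1)/2$, by a theorem of Pirola \cite{P}.

For a $d$-dimensional subvariety of a very generic abelian $g$-fold, with resolution $X$, Hodge theory gives $p_g(X)\geq\binom gd$. Generic vanishing gives $\chi(\omega_X)\geq g-d$ (see \cite{PP}). Lower bounds are also known for the gonality and the degree of irrationality \cite{V,CMNP}, and recently Engel and Schreieder \cite{ES} obtained an exponential bound for the degree. The obvious examples, complete intersections, are far more complicated: when the codimension is proportional to $g$, the logarithm of their genus has order $g\log g$. We prove that in intermediate dimension no subvariety has a smaller order.

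Denote by $\Sigma_m$ the $m$-th elementary symmetric polynomial.

\begin{theoA}
Let $A$ be a very generic polarized abelian variety of dimension $g$. Let $X$ be a smooth projective variety of dimension $d\geq1$ with a morphism to $A$ that is generically finite on its image, and set $c=g-d$. If $0\leq m\leq d$ and $2m<c$, then
\[
p_g(X)\geq\chi(\omega_X)\geq \Sigma_m(1,2,\ldots,c-m-1)\geq m!\,.
\]
\end{theoA}

For instance, $\chi(\omega_X)\geq d!$ as soon as $g>3d$. For $m\geq 1$, Maclaurin's inequality shows that the bound is at least $\big((c-m-1)^2/3m\big)^m$. It can therefore be read as the $m$-th power of Pirola's quadratic bound. Its main consequence is the following.

\begin{theoB}
Fix $0<\alpha\leq 1/2$ and let $\alpha g\leq d\leq(1-\alpha)g$. The least geometric genus $p(g,d)$ of a $d$-dimensional subvariety of a very generic principally polarized abelian variety of dimension $g$ satisfies
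\[
g^{(\alpha/2-o(1))g}\leq p(g,d)\leq g^g\qquad (g\to\infty).
\]
The same holds for the least value of $\chi(\omega_X)$.
\end{theoB}

We know of no earlier lower bound for these invariants that is more than exponential in $g$. Jacobians behave very differently: the subvariety $W_d$ has $p_g=\binom gd\leq 2^g$. For curves Theorem A only recovers the order of Pirola's bound, and it is weak in small codimension too. Whether the genus of curves grows factorially is not decided here (see Section \ref{sec:sharp}).

The proof goes as follows. Since $A$ is very generic, $X$ deforms with it. Contracting forms of $A$ with deformations that preserve their periods gives holomorphic $d$-forms on $X$. These are a version, in several parameters, of the adjoint forms of Collino and Pirola \cite{CP} and of Pirola and Zucconi \cite{PZ}. We choose them so that a single class in $H^1(\cO_A)$ kills them all. They then span a space of dimension at most $\chi(\omega_X)$ (see Section \ref{sec:adjoint}).

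The difficulty is to find many independent adjoint forms. We degenerate $A$ to a torus, raising the toric rank by one at each stage. As in \cite{BP,M}, the decisive fact is that the extension class of the limit is generic. It forces the components of the limit of $X$ to contain an infinite chain, which has to change direction many times (see Sections \ref{subsec:edges} and \ref{subsec:indep}). Each turn of the chain leads to a variety of dimension one less, and we show that suitably chosen turns contribute independently. In this way we gain a large factor at each of $m$ drops in dimension. The chain is a tropical object in the spirit of \cite{MZ}. Degenerations in many parameters were applied to cycle classes on abelian varieties in \cite{EGS,ES}.

\section{Notations and preliminaries}

All varieties are complex. A point is \emph{very generic} if it avoids a countable union of proper analytic subsets.

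Let $\be_1,\ldots,\be_g$ be the standard basis of $\C^g$, and let $N_i$ be the span of $\be_1,\ldots,\be_i$. A subspace of $\C^g$ is \emph{rational} if it is defined over $\mathbb Q$. For a subspace $S\subset\C^g$, we write $\Sym^2S$ for the space of symmetric $g\times g$ matrices with image in $S$.

For $\tau$ in the Siegel space, let $A_\tau=\C^g/(\Z^g+\tau\Z^g)$. We denote by $w$ the coordinate on $\C^g$ and by $\theta$ the principal polarization. Set
\[
y_a=\exp(2\pi\sqrt{-1}\,w_a),\qquad q_{ab}=\exp(2\pi\sqrt{-1}\,\tau_{ab}).
\]
Then $A_\tau=(\C^*)^g/\Lambda$, where $\lambda\in\Lambda=\Z^g$ multiplies $y_a$ by $\prod_b q_{ab}^{\lambda_b}$. We denote by $\Lambda_{>i}$ the subgroup defined by $\lambda_1=\cdots=\lambda_i=0$.

On a very generic $A_\tau$ every Hodge class is a multiple of a power of $\theta$ (see \cite{Mat}). In particular $A_\tau$ is simple. We will use two more facts.

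\begin{theorem}[\cite{GL1,GL2}]
\label{teo:GL}
Let $A$ be a simple abelian variety, $X$ a smooth projective variety and $X\to A$ a morphism that is generically finite on its image. For every non-zero $v\in H^1(\cO_A)$, the kernel of
$\cup\, v\colon H^0(\omega_X)\to H^1(\omega_X)$ has dimension $\chi(\omega_X)$.
\end{theorem}

Indeed, for $i>0$ the locus in $\Pic^0(A)$ where $H^i(\omega_X\otimes L)\neq0$ is proper by \cite{GL1}, and it is a finite union of translates of subtori by \cite{GL2}. Hence it is finite. By \cite[Section 3]{GL2} the complex $(H^\bullet(\omega_X),\cup\, v)$ is then exact in positive degrees.

\begin{theorem}[{\cite[Section 3.3]{K}}]
\label{teo:king}
Let $Z\to U$ be a proper holomorphic map from an irreducible complex space onto a manifold, with all fibres of dimension $j$. The integral of a smooth $2j$-form on the fibres, counted with their multiplicities, is a continuous function on $U$.
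\end{theorem}

\subsection{The universal family near a cusp}
\label{subsec:cusp}

Let $\cA\to A_g$ be the universal principally polarized abelian variety, with a sufficiently high level structure. Let $\bar\cA\to\bar A_g$ be a toroidal compactification. We refer to \cite[Chapters IV and VI]{FC} and \cite{N} for the following description.

The space $\bar A_g$ is built from a fan of cones of positive semidefinite matrices. Any cone generated by finitely many rational positive semidefinite matrices is covered by finitely many cones of the fan. Each maximal cone gives a point of $\bar A_g$. Near this point $\bar A_g$ is the affine toric variety of the cone, and suitable roots of the $q_{ab}$ are coordinates on the torus.

Over such a neighbourhood, $\bar\cA$ is the quotient, by a free and properly discontinuous action of $\Lambda$, of an open subset of a torus embedding with coordinates $(q,y)$. The fan of this embedding is supported on pairs $(Q,x)$, where $Q$ is positive semidefinite and $x$ lies in the image of $Q$.

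\section{Adjoint forms}
\label{sec:adjoint}

Let $\cX\to U$ be a smooth projective family of $d$-dimensional varieties over an open subset of the Siegel space. Suppose that it has a map to the universal family that is generically finite on the image on each fibre.

Fix subspaces $S_0\subset S\subset\C^g$ with $\dim S/S_0=1$, and set $P=\Sym^2S_0$. For $p\in\cX$ let $E_p\subset T_p\cX$ be the preimage of $P$ under $d\tau$. The function $w$ is defined on $\cX$ up to adding $\mu+\tau\lambda$, with $\mu,\lambda\in\Z^g$. Since $\xi\lambda\in S$ for all $\xi\in P$, the map
\begin{equation}
\label{eq:gauss}
(dw,d\tau)\colon E_p\longrightarrow W:=\C^g/S\oplus P
\end{equation}
is well defined.

\begin{defin}
The \emph{Pl\"ucker vector} of a linear map $E\to W$ is the image in $\bigwedge W$ of a generator of $\det E$. It is defined up to a non-zero scalar, and it may be zero.
\end{defin}

On a fibre $X$ we have $\det E^*\simeq\omega_X\otimes\det P^*$. So every $\Omega\in\bigwedge^{d+\dim P}W^*$ pulls back, through \eqref{eq:gauss}, to a holomorphic $d$-form $\eta_\Omega$ on $X$. We call it an \emph{adjoint form}.

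\begin{prop}
\label{prop:adjoint}
Let $X$ be the fibre over a point $\tau_0$ such that $A_{\tau_0}$ is simple. As $p$ varies in $X$, the Pl\"ucker vectors of \eqref{eq:gauss} span a space of dimension at most $\chi(\omega_X)$.
\end{prop}

\begin{proof}
This span is dual to the space of adjoint forms. By Theorem \ref{teo:GL}, it is enough to find a non-zero $v\in H^1(\cO_{A_{\tau_0}})$ with $\eta_\Omega\cup v=0$ for all $\Omega$.

Choose $s\in S\setminus S_0$. Let $v$ be the class of the homomorphism $\mu+\tau_0\lambda\mapsto s^t\lambda$ on the period lattice. This homomorphism is non-zero and vanishes on $\Z^g$, so it does not extend to a $\C$-linear form. Hence $v\neq0$.

Restrict the family to $\tau_0+P+\C\, ss^t$, and let $\zeta$ be the coordinate along $ss^t$. Using $dw$ modulo $S$ and the $P$-component of $d\tau$, we pull $\Omega$ back to a single-valued form on the total space. Let $h$ be a linear form on $\C^g$ with $h(S_0)=0$ and $h(s)=1$. Along a loop in a fibre with class $\mu+\tau\lambda$, the form $h(dw)$ changes by $(s^t\lambda)\,d\zeta$. So the form of top degree $h(dw)\wedge\Omega$ changes by $(s^t\lambda)\,d\zeta\wedge\Omega$.

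Dividing by a constant volume form of the base, we get a holomorphic $d$-form on the universal cover of $X$. Up to a constant factor, it changes by $(s^t\lambda)\,\eta_\Omega$ under deck transformations. Thus the cocycle representing $\eta_\Omega\cup v$ is a coboundary.
\end{proof}

\section{Main theorem}
\label{sec:main}

Every polarized abelian variety is isogenous to a principally polarized one, and $p_g\geq\chi$ by Theorem \ref{teo:GL}. So Theorem A reduces to the next statement.

\begin{theorem}
\label{teo:main}
Let $A$ be a very generic principally polarized abelian variety of dimension $g=d+c$, with $d\geq1$. Let $X$ be a smooth projective $d$-fold with a map to $A$ that is generically finite on its image. If $0\leq m\leq d$ and $2m<c$, then $\chi(\omega_X)\geq\Sigma_m(1,\ldots,c-m-1)$.
\end{theorem}

Set $\chi=\chi(\omega_X)$. Maps from smooth projective varieties to fibres of $\cA$ form countably many algebraic families. As $A$ is very generic, our map belongs to a family that dominates $A_g$. We cut its base down to one that is generically finite and dominant over $A_g$, and we compactify.

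By \cite[Theorem 2.1, Propositions 3.1 and 4.4]{AK}, after birational modifications we obtain a morphism of projective varieties $f\colon\cX\to T$, with a map to $\bar\cA\to\bar A_g$, such that:
\begin{itemize}
\item $T$ is smooth, and $T\to\bar A_g$ is surjective and generically finite;
\item $f$ is an equidimensional toroidal morphism of toroidal embeddings without self-intersection;
\item the boundary of $T$ contains the preimage of the boundary of $\bar A_g$, and the boundary of $\cX$ is the preimage of that of $T$;
\item the fibres off the boundary are smooth $d$-folds, generically finite on their images in $\cA$, with $\chi(\omega)=\chi$.
\end{itemize}

\subsection{A maximal degeneration}

\begin{lemma}
\label{lem:corner}
There is a polydisc $\Delta\subset T$, lying over one of the neighbourhoods of Section \ref{subsec:cusp}, with the following properties. The boundary is the union of the coordinate hyperplanes $z_k=0$, $1\leq k\leq g(g+1)/2$, and
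\[
q_{ab}=\prod_k z_k^{Q^k_{ab}},
\]
where the $Q^k$ are linearly independent positive semidefinite matrices. For each $i$, those $Q^k$ that belong to $\Sym^2N_i$ span it.
\end{lemma}

\begin{proof}
The cone $\kappa'$ generated by the matrices $\be_a\be_a^t$ and $(\be_a-\be_b)(\be_a-\be_b)^t$ is covered by finitely many maximal cones of the fan. Cover the preimage in $T$ of each corresponding point of $\bar A_g$ by finitely many polydiscs adapted to the boundary. On each polydisc, $q_{ab}$ is a unit times a monomial in the boundary coordinates. The exponents form positive semidefinite matrices, which generate a rational cone.

Let $Q$ be an integral interior point of one of our maximal cones. A generic arc along which $q_{ab}$ has order $Q_{ab}$ lifts to $T$ after a finite base change. So $Q$ lies in the cone of one of the polydiscs. Hence these finitely many closed cones cover $\kappa'$.

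For each $i$ choose $M_i\in\kappa'\cap\Sym^2N_i$ lying in no rational hyperplane of $\Sym^2N_i$. Set $M_i(\delta)=\delta M_1+\cdots+\delta^iM_i$. The cone $\kappa$ of some polydisc contains $M_g(\delta)$ for a sequence of positive $\delta$ tending to $0$.

Let $\varphi\geq0$ be one of finitely many non-trivial rational inequalities defining $\kappa$. Let $l$ be the least index such that $\varphi\neq 0$ on $\Sym^2N_l$. Then $\varphi(M_l)>0$. So, for each $i$, either $\varphi$ vanishes on $\Sym^2N_i$ or $\varphi(M_i(\delta))>0$ for all small $\delta$. It follows that $\kappa\cap\Sym^2N_i$ spans $\Sym^2N_i$.

For $i=g$ this says that every coordinate is a boundary coordinate and that the $Q^k$ are independent. The units can then be absorbed in the coordinates. Finally, a sum of positive semidefinite matrices lies in $\Sym^2N_i$ only if each summand does.
\end{proof}

Let $\kappa_i$ be the cone generated by the $Q^k\in\Sym^2N_i$. Let $\Delta_i\subset\Delta$ be the locus where the corresponding $z_k$ vanish, and $\Delta_i^\circ$ its open stratum. We may assume $|z_k|<1$ on $\Delta$. The $q_{ab}$ with $a\leq b$ and $b>i$ are invertible on $\Delta_i^\circ$ and are local coordinates there. Each $t\in\Delta_i^\circ$ gives a principally polarized abelian variety
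\[
B_t=(\C^*)^{g-i}/\Lambda_{>i},
\]
with coordinates $y_{i+1},\ldots,y_g$. It is very generic when $t$ is.

By Section \ref{subsec:cusp}, $f^{-1}(\Delta)$ has a covering $\widetilde\cX$ with group $\Lambda$. On $\widetilde\cX$ the $y_a$ are meromorphic functions, invertible off the boundary. From now on a \emph{cone} is the cone $\sigma$ of a connected stratum of $\widetilde\cX$. We write $\spn\sigma$ for its complex span. The orders of the $q_{ab}$ and of the $y_a$ give rational linear maps
\[
Q\colon\spn\sigma\to\Sym^2\C^g,\qquad x\colon\spn\sigma\to\C^g,
\]
compatible with faces. For $\lambda\in\Lambda$ and $\nu\in\spn\sigma$ we have
\begin{equation}
\label{eq:action}
Q(\lambda\nu)=Q(\nu),\qquad x(\lambda\nu)=x(\nu)+Q(\nu)\lambda .
\end{equation}

Since $f$ is equidimensional, $Q(\sigma)$ is a face of $\kappa_g$ (see \cite[Lemma 4.1]{AK}). Let $Z_\sigma\subset f^{-1}(\Delta)$ be the image of the closed stratum of $\sigma$. It is normal, and it is proper and equidimensional over the corresponding closed stratum of $\Delta$. Its fibres have dimension
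\[
j(\sigma)=d-\dim L_\sigma,\qquad\text{where } L_\sigma=\ker Q\subset\spn\sigma .
\]
Every $Z_\sigma$ meets the compact fibre $f^{-1}(0)$. So there are finitely many cones modulo $\Lambda$.

We say that $\sigma$ has \emph{level} $i$ if $Q(\sigma)=\kappa_i$. In this case $x(\spn\sigma)\subset N_i$, by Section \ref{subsec:cusp}. For the same reason $y_{i+1},\ldots,y_g$ are invertible near the fibres over $\Delta_i^\circ$. If $\lambda\sigma=\sigma$, then $\lambda$ acts trivially on $\sigma$, because there is no self-intersection. Then \eqref{eq:action} gives $\lambda\in\Lambda_{>i}$. Therefore $(y_{i+1},\ldots,y_g)$ defines, for $t\in\Delta_i^\circ$, a morphism $Z_{\sigma,t}\to B_t$. The integer
\[
\deg\sigma=\int_{Z_{\sigma,t}}\theta^{j(\sigma)}\geq0
\]
is continuous in $t\in\Delta_i^\circ$, hence constant.

\begin{defin}
A cone $\sigma$ of level $i$ is \emph{good} if $\deg\sigma>0$. A cone $\sigma'$ of higher level lies \emph{over} $\sigma$ if $\sigma$ is the face $\sigma'\cap Q^{-1}(\kappa_i)$ of $\sigma'$.
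\end{defin}

The zero cone $o$ of an open stratum is good, has level $0$, and satisfies $j(o)=d$.

\subsection{Vertices and edges}
\label{subsec:edges}

In this section $\sigma$ is a good cone of level $i-1$, and $j=j(\sigma)$ satisfies $1\leq j\leq g-i$.

\begin{defin}
A \emph{vertex} is a cone $v$ of level $i$ over $\sigma$ with $L_v=L_\sigma$. An \emph{edge} is a cone $e$ of level $i$ over $\sigma$ such that $\dim L_e/L_\sigma=1$ and the coordinate $x_i$ does not vanish on $L_e$.
\end{defin}

For a vertex $v$, the map $Q$ identifies $\spn v/L_\sigma$ with $\Sym^2N_i$. So $x$ induces a map
\[
x_v\colon\Sym^2N_i\to N_i/x(L_\sigma).
\]
The \emph{direction} of an edge $e$ is the vector $u_e\in x(L_e)/x(L_\sigma)$ whose $i$-th coordinate is $1$. This makes sense because $x(L_\sigma)\subset N_{i-1}$.

An edge $e$ has exactly two vertices among its faces. Indeed, the map of quotient cones $e/\sigma\to\kappa_i/\kappa_{i-1}$ sends only $0$ to $0$, so its fibre over an interior point is a compact segment. Faces map onto faces. Hence the two ends of the segment lie on two facets, each mapping isomorphically onto $\kappa_i/\kappa_{i-1}$. We can name these vertices $v,v'$ so that
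\begin{equation}
\label{eq:length}
x_{v'}(\xi)-x_v(\xi)=\ell_e(\xi)\,u_e,
\end{equation}
where the linear form $\ell_e$ is positive on the interior of $\kappa_i$. We say that $e$ \emph{starts} at $v$ and \emph{ends} at $v'$.

\begin{prop}
\label{prop:vertex}
There is a good vertex.
\end{prop}

\begin{proof}
Fix $t\in\Delta_i^\circ$. The form $\omega=\frac{\sqrt{-1}}2\sum_{b>i}dw_b\wedge d\bar w_b$ is smooth on $\widetilde\cX$ over a neighbourhood of $t$, and its restriction to the fibres is $\Lambda$-invariant. By a partition of unity, this restriction comes from a smooth form on $\cX$ over the same neighbourhood.

For very generic $t'\in\Delta_{i-1}^\circ$, the push-forward of $Z_{\sigma,t'}$ to $B_{t'}$ has class proportional to a power of $\theta$. The Hermitian matrix of $\theta$ is the inverse of $(\operatorname{Im}\tau_{ab})_{a,b\geq i}$. Hence
\[
\int_{Z_{\sigma,t'}}\omega^j=\binom{g-i+1}{j}^{-1}\deg\sigma\cdot\Sigma_j(\mu_1,\ldots,\mu_{g-i}),
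\]
where the $\mu_k$ are the eigenvalues of $(\operatorname{Im}\tau_{ab})_{a,b>i}$. As $t'\to t$, this matrix has a positive definite limit. Since $j\leq g-i$, Theorem \ref{teo:king} shows that $\omega^j$ has positive integral on some component of the fibre of $Z_\sigma$ over $t$.

This is a component of $Z_{v,t}$ for a cone $v\supset\sigma$ of level $i$ with $j(v)=j$. So $L_v=L_\sigma$, and $v$ lies over $\sigma$ for dimension reasons. The component is generically finite on its image in $B_t$, so $v$ is good.
\end{proof}

\begin{prop}
\label{prop:edge}
Let $v$ be a vertex. If $v$ is good, or if a good edge ends at $v$, then a good edge starts at $v$.
\end{prop}

\begin{proof}
On $\spn v$ we have $x_i=\varphi\circ Q$ for a rational linear form $\varphi$ on $\Sym^2N_i$. Choose an integer $n>0$ and a Laurent monomial $z^\beta$, in the coordinates vanishing on $\Delta_i$, whose order is $n\varphi$. Then $\psi=y_i^n/z^\beta$ is invertible along the open stratum of $v$.

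Let $t\in\Delta_i^\circ$ be very generic. Let $\cM\in\Pic^0(B_t)$ be the line bundle with multipliers $q_{ib}(t)$, $b>i$. These numbers vary independently of $B_t$, so $\cM$ is not torsion. On the normal space $Z_{v,t}$, the function $\psi$ is a meromorphic section of the pull-back of $\cM^n$.

The divisor of $\psi$ is supported on the $Z_{e,t}$, where $e$ is a cone of level $i$ having $v$ as a facet. The order $\ord_e\psi$ has the sign of $x_i-\varphi\circ Q$ on $e\setminus v$. If $x_i$ vanishes on $L_e$, the order is zero. Otherwise consider the face $e'=e\cap Q^{-1}(\kappa_{i-1})$. Since $x_i$ vanishes on $L_{e'}$, we have $L_\sigma\subset L_{e'}\subsetneq L_e$, and so $e'=\sigma$. Thus $e$ is an edge. The order is positive if $e$ starts at $v$, and negative if it ends there.

As $\cM$ is numerically trivial, intersecting with $\theta^{j-1}$ gives
\[
\sum_e \ord_e\psi\cdot\deg e=0 ,
\]
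where the sum runs over the edges at $v$, modulo the stabilizer of $v$. So it is enough to know that some edge at $v$ is good.

Suppose that $v$ is good and no edge at $v$ is. Then the image in $B_t$ of the divisor of $\psi$ has dimension at most $j-2$, while that of $Z_{v,t}$ has dimension $j$. Cutting with $j-1$ generic very ample divisors of $B_t$, we find a complete curve in $Z_{v,t}$ that misses the divisor of $\psi$ and is not contracted in $B_t$. The pull-back of $\cM^n$ to this curve is trivial. Since $B_t$ is simple, the curve generates it. Hence $\cM$ is torsion, a contradiction.
\end{proof}

\subsection{Independence of the limits}
\label{subsec:indep}

Choose a subspace $S\subset\C^g$ of dimension $c-m$ that meets trivially every rational subspace of dimension at most $d+m$. A very generic subspace will do. Then
\[
a_i:=\dim (S\cap N_i)=\max\{0,\,i-d-m\}.
\]
For $d+m<i<g$, choose $s_i\in S\cap N_i$ with $i$-th coordinate $1$, and set
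\[
P^i=\{s_is^t+ss_i^t \;:\; s\in S\cap N_i\}\subset\Sym^2N_i.
\]
For the other values of $i$ set $P^i=0$. For $i<g$ the map $\xi\mapsto\xi\be_i$ is an isomorphism $P^i\to S\cap N_i$. We apply Section \ref{sec:adjoint} with $S_0=S\cap N_{g-1}$, so that $P=\bigoplus_iP^i$. Write $P^{>i}=\bigoplus_{k>i}P^k$.

A cone $\gamma$ is \emph{maximal} if it has level $g$ and $j(\gamma)=0$. Its stratum is then a point.

\begin{defin}
Let $\sigma$ be a cone of level $i<g$, and let $R$ be a rational subspace with $x(L_\sigma)\subset R\subset N_i$. For a maximal cone $\gamma$ over $\sigma$, let $\rho_{\sigma,R}(\gamma)$ be the Pl\"ucker vector of
\begin{equation}
\label{eq:rho}
(x,Q)\colon\big(\spn\gamma\cap Q^{-1}(P^{>i})\big)/L_\sigma\longrightarrow W(i,R):=\C^g/(S+R)\oplus P^{>i}.
\end{equation}
We denote by $r(\sigma,R)$ the dimension of the span of all these vectors.
\end{defin}

\begin{prop}
\label{prop:limit}
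We have $r(o,0)\leq\chi$.
\end{prop}

\begin{proof}
Since $f$ is toroidal, $d\log q$ maps the logarithmic tangent bundle of $\widetilde\cX$ onto $\Sym^2\C^g$ at every point. So the preimage $E$ of $P$ is a vector bundle, and $(d\log y,d\log q)$ is a holomorphic map from $E$ to $\C^g/S\oplus P$. Off the boundary it is $2\pi\sqrt{-1}$ times the map \eqref{eq:gauss}. At the point of a maximal cone $\gamma$, the logarithmic tangent space is $\spn\gamma$ and the map is $(x,Q)$.

Take maximal cones with independent Pl\"ucker vectors. Their points lie over $0\in\Delta$. As $f$ is open, we can move them slightly so that they all lie over one very generic point of $\Delta$. The Pl\"ucker vectors stay independent, and Proposition \ref{prop:adjoint} applies.
\end{proof}

The next result is the core of the proof.

\begin{prop}
\label{prop:rank}
Let $\sigma$ be a good cone of level $l<g$. Let $R$ be a rational subspace with $x(L_\sigma)\subset R\subset N_l$ and $\dim R+2j(\sigma)\leq d+m$. Then
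\[
r(\sigma,R)\geq\Sigma_{j(\sigma)}(a_{l+1},\ldots,a_{g-1}).
\]
\end{prop}

\begin{proof}
We use descending induction on $l$. Set $i=l+1$ and $j=j(\sigma)$.

Suppose that $j=0$. A point of the closed stratum of $\sigma$ over $0\in\Delta$ gives a maximal cone over $\sigma$. Its Pl\"ucker vector projects to a generator of $\det P^{>l}$, so $r(\sigma,R)\geq1$. If $j>g-i$, the right-hand side is zero. These two cases cover $l=g-1$.

We may therefore assume $1\leq j\leq g-i$, so that Section \ref{subsec:edges} applies. We abbreviate $a=a_i$ and $\rho=\rho_{\sigma,R}$. Note that $W(l,R)=P^i\oplus W(i,R)$.

\medskip

\emph{Step I: the contribution of a vertex.}

\noindent Let $v_0$ be a good vertex, given by Proposition \ref{prop:vertex}. We compose all the maps \eqref{eq:rho} for $(\sigma,R)$ with the automorphism of $W(l,R)$ that fixes $W(i,R)$ and sends $\xi\in P^i$ to $\xi-x_{v_0}(\xi)$. This does not change $r(\sigma,R)$.

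Let $\xi_1,\ldots,\xi_a$ be a basis of $P^i$, and let $\gamma$ be a maximal cone over $v_0$. Lifting the $\xi_k$ to $\spn{v_0}$, we find
\[
\rho(\gamma)=\xi_1\wedge\cdots\wedge\xi_a\wedge\rho_{v_0,R}(\gamma).
\]
By induction, these vectors span a space $F_0$ with
\[
\dim F_0\geq\Sigma_j(a_{i+1},\ldots,a_{g-1}).
\]
If $a=0$, we are done. Assume $a>0$. Then $i>d+m\geq\dim R+2$.

\medskip

\emph{Step II: a chain with many turns.}

\noindent By Proposition \ref{prop:edge} there are vertices $v_1,v_2,\ldots$ and good edges $e_1,e_2,\ldots$ such that $e_n$ starts at $v_{n-1}$ and ends at $v_n$. Let $u_n\in N_i/R$ be the class of the direction of $e_n$.

Any infinite set of indices contains a pair $n<n'$ with $v_{n'}=\lambda v_n$ for some $\lambda\in\Lambda$. Such a $\lambda$ fixes $\sigma$, so it lies in $\Lambda_{>i-1}$. By \eqref{eq:action} and \eqref{eq:length}, for all $\xi\in\Sym^2N_i$ we have
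\begin{equation}
\label{eq:period}
x_{v_{n'}}(\xi)-x_{v_n}(\xi)=\sum_{n<k\leq n'}\ell_{e_k}(\xi)\,u_k=\lambda_i\,\xi\be_i\qquad\text{in } N_i/R.
\end{equation}
Taking the $i$-th coordinate at an interior point of $\kappa_i$ gives $\lambda_i>0$. So the $u_k$ with $n<k\leq n'$ span $N_i/R$, which has dimension at least $2$. Call $n$ a \emph{turn} if $u_n\neq u_{n+1}$. We have shown that there are infinitely many turns.

For a turn $n$, define
\[
\phi_n=(x_{v_n}-x_{v_0})|_{P^i}\colon P^i\to N_i/R.
\]
The first of these maps takes values in $\C u_n$, and each later $\phi_n$ differs from the preceding one by a map with values in $\C u_n$. So, as we intersect the kernels of the $\phi_n$ one after the other, the dimension drops by at most one at a time.

The intersection of all the kernels is zero. Indeed, apply \eqref{eq:period} to a pair of turns. For $\xi$ in the intersection it gives $\xi\be_i\in R$. But $\xi\be_i\in S$ and $S\cap R=0$, so $\xi=0$.

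Hence the dimension drops at exactly $a$ turns $n_1<\cdots<n_a$. Choose $\xi_b$ in the intersection just before the $b$-th drop but not after it. After rescaling, we get a basis $\xi_1,\ldots,\xi_a$ of $P^i$ such that
\begin{equation}
\label{eq:triangular}
\phi_{n_b}(\xi_b)=u_{n_b},\qquad \phi_{n_{b'}}(\xi_b)=0\quad\text{for } b'<b .
\end{equation}

\medskip

\emph{Step III: the chosen turns contribute independently.}

\noindent Fix $b$, and set $n=n_b$ and $e=e_{n+1}$. The vectors $u_n$ and $u_{n+1}$ are distinct and have $i$-th coordinate $1$, so they are independent. The rational subspace
\[
R_b=R+\C u_n+\C u_{n+1}\subset N_i
\]
contains $x(L_e)$ and satisfies $\dim R_b+2j(e)=\dim R+2j\leq d+m$. So the inductive hypothesis applies to $(e,R_b)$. Moreover $S\cap R_b=0$. Hence $u_n$ and $u_{n+1}$ remain independent in $\C^g/(S+R)$.

Let $\gamma$ be a maximal cone over $e$. To compute $\rho(\gamma)$, we use a basis made of lifts of the $\xi_k$ to $\spn{v_n}$, a generator of $L_e/L_\sigma$, and lifts of a basis of $(\spn\gamma\cap Q^{-1}(P^{>i}))/L_e$. This gives
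\begin{equation}
\label{eq:wedge}
\rho(\gamma)=\bigwedge_{k=1}^a\big(\xi_k+\phi_n(\xi_k)\big)\wedge u_{n+1}\wedge\rho'(\gamma),
\end{equation}
where $\rho'(\gamma)\in\bigwedge W(i,R)$ is a lift of $\rho_{e,R_b}(\gamma)$. Let $F_b$ be the span of $F_{b-1}$ and of the vectors \eqref{eq:wedge}.

Write $\bigwedge W(l,R)=\bigwedge P^i\otimes\bigwedge W(i,R)$. Let $D_b$ be the linear map to $\bigwedge W(i,R)$ that takes the coefficient of $\xi_1\wedge\cdots\wedge\widehat{\xi_b}\wedge\cdots\wedge\xi_a$. It kills $F_0$. By \eqref{eq:triangular} it also kills the vectors \eqref{eq:wedge} coming from any $b'<b$. So it kills $F_{b-1}$. For the vectors coming from $b$ itself,
\[
D_b\,\rho(\gamma)=\pm\, u_n\wedge u_{n+1}\wedge\rho'(\gamma).
\]
Multiplication by $u_n\wedge u_{n+1}$ embeds $\bigwedge W(i,R_b)$ in $\bigwedge W(i,R)$. Therefore
\[
\dim F_b-\dim F_{b-1}\geq r(e,R_b)\geq\Sigma_{j-1}(a_{i+1},\ldots,a_{g-1}).
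\]
Summing over $b=1,\ldots,a_i$, we conclude that
\begin{align*}
r(\sigma,R)&\geq\Sigma_j(a_{i+1},\ldots,a_{g-1})+a_i\,\Sigma_{j-1}(a_{i+1},\ldots,a_{g-1})\\
&=\Sigma_j(a_i,\ldots,a_{g-1}).\qedhere
\end{align*}
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{teo:main}}

We first lower $j$ from $d$ to $m$. Set $\sigma_0=o$. For $1\leq i\leq d-m$, suppose that $\sigma_{i-1}$ is a good cone of level $i-1$ with $j(\sigma_{i-1})=d-i+1$. This number lies between $1$ and $g-i$. So Propositions \ref{prop:vertex} and \ref{prop:edge} give a good edge $\sigma_i$ over $\sigma_{i-1}$.

Set $R_i=x(L_{\sigma_i})\subset N_i$. For these values of $i$ we have $P^i=0$ and $S\cap N_i=0$. So the direction $u$ of $\sigma_i$ is non-zero in $\C^g/(S+R_{i-1})$. For a maximal cone $\gamma$ over $\sigma_i$, the vector $\rho_{\sigma_{i-1},R_{i-1}}(\gamma)$ is the product of $u$ with a lift of $\rho_{\sigma_i,R_i}(\gamma)$. Thus
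\[
r(\sigma_{i-1},R_{i-1})\geq r(\sigma_i,R_i).
\]

Now $j(\sigma_{d-m})=m$ and $\dim R_{d-m}\leq d-m$, so Proposition \ref{prop:rank} applies. Together with Proposition \ref{prop:limit} it gives
\[
\chi\geq r(o,0)\geq r(\sigma_{d-m},R_{d-m})\geq\Sigma_m(a_{d-m+1},\ldots,a_{g-1}).
\]
The non-zero terms among these $a_i$ are $1,2,\ldots,c-m-1$. This proves Theorem \ref{teo:main}. \qed

\section{Subvarieties of least genus}
\label{sec:sharp}

Complete intersections provide the upper bound in Theorem B.

\begin{prop}
\label{prop:upper}
Let $1\leq c<g$. A generic principally polarized abelian variety $A$ of dimension $g$ contains a smooth irreducible subvariety $Y$ of codimension $c$ with $p_g(Y)\leq c^g+\binom gc$.
\end{prop}

\begin{proof}
The theta divisor of $A$ is smooth. So $c$ generic translates $\Theta_1,\ldots,\Theta_c$ meet transversally in a connected subvariety $Y$. The Koszul complex resolves $\omega_Y$ by sums of the line bundles $\cO_A(\sum_{k\in I}\Theta_k)$, which are ample unless $I=\emptyset$. Hence
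\[
h^0(\omega_Y)\leq h^0(\Theta_1+\cdots+\Theta_c)+h^c(\cO_A)=c^g+\binom gc .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem B]
Apply Theorem A with $m=\min\{d,\lfloor(c-1)/2\rfloor\}$. Since $m\geq\alpha g/2-1$, we get $p_g\geq\chi\geq m!\geq g^{(\alpha/2-o(1))g}$. The upper bound follows from Proposition \ref{prop:upper}, because $(g-1)^g+2^g\leq g^g$ for $g\geq3$.
\end{proof}

Theorem B suggests that complete intersections give the right order in every codimension.

\begin{conj}
\label{conj}
There is a constant $\varepsilon>0$ such that $p(g,g-c)\geq c^{\varepsilon g}$ whenever $2\leq c<g$.
\end{conj}

\subsection{Some remarks on Conjecture \ref{conj}}

Theorem B proves the inequality for $\alpha g\leq c\leq(1-\alpha)g$, with $\varepsilon$ depending on $\alpha$. Our method does not reach either end of the range. For small $c$ the adjoint forms are too few, since their number is bounded in terms of $c$ by a polynomial in $g$. For small $d$ we gain a factor only when the dimension drops, which happens at most $d$ times.

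The equation \eqref{eq:period} shows where Jacobians differ. For a generic abelian variety the period of the chain depends on $i$ independent parameters, and this forces about $i$ turns. For a Jacobian the extension class is a difference of two points on a curve, as in \cite{M}, so it has only two parameters.

\end{document}
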